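# Quadratic word equations are NP-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** A system of word equations is *quadratic* if every variable occurs in it at most twice. We prove that every solvable quadratic system of length $n$ has a solution of length at most $2^{\mathrm{poly}(n)}$. Hence satisfiability of quadratic word equations is NP-complete. Membership in NP had been open since Robson and Diekert proved NP-hardness in 1999.

## 1. Introduction

A word equation $U=V$ asks for words which, substituted for the variables, make $U$ and $V$ equal. Satisfiability is in PSPACE [10], and it is in NP for any class of equations whose shortest solutions have singly exponential length [11].

Robson and Diekert [12] proved that quadratic equations are NP-hard. The best known bound on their shortest solutions was doubly exponential. Membership in NP was known only for subclasses:

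- variable-sparse and $k$-ordered equations (Day, Manea and Nowotka [3]);
- *regular* equations, in which every variable occurs at most once on each side (Day and Manea [2]);
- quadratic equations in which one side has no repeated variable, and some related classes (Yonemoto [14], who records the general case as open).

In free groups, unconstrained quadratic equations are NP-complete [6]. Diekert, Frid, Natterer and Thumm [4] ask whether this upper bound survives twists or rational constraints. Their question contains the problem of Robson and Diekert, because positivity is a rational constraint.

**Theorem 1.** *There is a polynomial $p$ such that every solvable quadratic system of word equations of length $n$, over any alphabet, has a solution whose values all have length at most $2^{p(n)}$. Consequently, satisfiability of quadratic word equations, and of quadratic systems, is NP-complete.*

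**Corollary.** *It is NP-complete to decide whether a quadratic equation in a free group has a solution in positive words.*

We make no claim about general twists or rational constraints, or about non-quadratic equations.

**Outline.** Section 2 reduces Theorem 1 to a single conjugacy equation. The hard case is that both sides have a repeated variable, so that the associated surface is non-orientable. Section 3 gives an identity that rearranges such an equation while preserving solvability. Outside one symmetric family, we classify equations up to these rearrangements. Sections 4–7 view a solution as a curve on a train track. We shorten the curve directly in the symmetric case. In the other case we use the track to build a short solution of a rearranged equation.

**Results used.** Besides standard surface topology, the length bound uses two published theorems.

- **Day–Manea** [2, Theorem 8.11]. The Nielsen graph of a regular equation of length $n$ has diameter $O(n^{12})$. Undoing a Nielsen step at most doubles lengths, so a solvable regular equation has a solution of length $2^{O(n^{12})}$.
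- **Kotzig** [8]. If a nonempty graph has a unique perfect matching, then some edge of that matching is a bridge.

The connection between curves and quadratic equations was exploited in [13]; for train tracks see [9]. Our classification is analogous to that of Rauzy classes [7], and Lemma 6 was suggested by the Arnoux–Yoccoz example [1]. The periodicity behind rule R3 below is also used in [5].

## 2. Reduction to one conjugacy equation

A *system* may contain *linear* equations $U=V$ and *cyclic* equations $U\sim V$. A cyclic equation asks that the two values be conjugate, and we read its sides as cyclic words. Recall that words $U,V$ are conjugate if and only if $Ux=xV$ for some $x$, and then one can take $|x|\le |U|$.

Fix a solution, and for each cyclic equation a rotation aligning its sides. Every equation then spells a *row* of positions. Each position has two *faces*, one from each side. Corresponding faces in the two occurrences of a variable are *paired*, and all other faces are *terminal*. The pairings chain the positions into *orbits*. An orbit is either closed or a path with two terminal faces.

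Deleting an orbit that contains no constant gives another solution. After all such deletions, the variables that occur only once have total length at most the number of constants, and we may substitute their values. So **from now on every variable occurs exactly twice**.

The size $|E|$ of a system counts its symbols and equations. For solvable $E$, let $m(E)$ be the least $M\ge1$ such that some solution has all values of length at most $M$. A class of solvable systems is *short* if $m(E)\le 2^{\mathrm{poly}(|E|)}$ on that class. All polynomials and implied constants are absolute.

A *block* is a system consisting of one cyclic equation $A\sim B$. Its variables have three types: those occurring twice in $A$, those occurring twice in $B$, and *crossing* variables, which occur once on each side. A block is *wild* if the first two types both occur, and *tame* otherwise. It is *full* if all three types occur.

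**Lemma 2.** *Solvable tame blocks are short.*

*Proof.* Suppose no variable occurs twice in $B$. Comparing lengths, the variables occurring twice in $A$ have total length at most the number of constants. Substitute their values. Then $Ax=xB$ is regular, and the Day–Manea theorem applies. ∎

**Lemma 3.** *Every solvable system $E$ can be transformed into a solvable system $E'$ of cyclic equations with $m(E)\le 2^{\mathrm{poly}(|E|)}m(E')$, without increasing the number of symbols or of constants.*

*Proof.* Fix a solution and choose a linear equation. Apply the first applicable rule below until the equation is empty. Then discard it and treat the next one.

- **R1.** Erase a variable whose value is empty.
- **R2.** If the two sides begin with the same symbol, cancel it.
- **R3.** If, up to exchanging sides, the equation is $xU=PxQ$ with $x$ a variable, replace it by $P\sim x'$ and $U=x'Q$.
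- **R4.** Otherwise the sides begin with a variable $x$ and a symbol $s$ whose value is no longer than that of $x$. Substitute $x\mapsto sx$ and cancel $s$.

R3 is valid because $xU=PxQ$ holds exactly when $Px=xx'$ and $U=x'Q$ for some $x'$. Each rule carries the solution along, and undoing it at most doubles $m$.

The current equation never grows. Consider the steps on it that leave its length unchanged. They are instances of R4 in which both occurrences of $x$ are on the same side, and they move $s$ to that side.

If $s$ is a variable with both occurrences in the equation, then it now has one on each side. It cannot move again without triggering R3. So there are at most $|E|$ such steps before the equation shrinks. Between two of them, $x$ stays the same and the other side loses a symbol at every step. Thus the equation shrinks within $O(|E|^2)$ steps, and the whole process takes $O(|E|^4)$ steps. ∎

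**Lemma 4.** *Let $E=R\cup C$ be a system of cyclic equations, divided into two parts, with a given solution. Call a variable inner if both its occurrences lie in $R$. Let $v$ be the number of inner variables plus the number of equations of $R$. There are solvable systems $R',C'$ with*
$$m(E)\le O(|E|)\,m(R')\,m(C')$$
*and the following properties.*

1. *$R'$ arises from $R$ by replacing the words between inner variables with constant words, and $|R'|=O(v)$.*
2. *$C'$ arises from $C$ by substituting words for the variables shared with $R$, and $|C'|=O(|E|)$. It has a solution with the same rows as $C$, whose orbits are those of $E$ with the positions of $R$ skipped.*

*Proof.* A *segment* is a maximal factor of a side of $R$ without inner variables. A side with no inner variable is cut at a symbol boundary to make one segment. Using only inner variables, chain the positions of $R$ into cycles and into paths that end in segments.

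If a path contains no first face of a segment or of an inner occurrence, then the preceding positions also form a path. Hence the paths fall into $O(v)$ *strips* of consecutive parallel paths. Delete the cycles, and replace each strip by a single path carrying a new letter. This gives $R'$ and a solution of it.

Each strip identifies two intervals of segments. Cut the strips lengthwise wherever one of these intervals contains a boundary between symbols. This gives $O(|E|)$ pieces. Name a piece by a new variable if both its ends lie in shared variables. Otherwise name it by the constant at an end. Each shared variable is now a word in these names, and substitution gives $C'$.

A solution of $C'$ gives values to the strips such that every segment is the product of its strips. Substituting these values for the new letters in a solution of $R'$ solves $E$. ∎

**Proposition 5.** *If solvable blocks with a crossing variable are short, then all solvable systems are short.*

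*Proof.* The *incidence graph* of a system has the equations as vertices and the variables as edges. Let $\kappa$ be its cycle rank plus the number of cyclic equations. If all equations are cyclic, $\kappa$ is the number of variables plus the number of components. No rule of Lemma 3 increases $\kappa$, and erasing a variable that is not a bridge decreases it.

By Lemma 3 we may assume that all equations are cyclic.

*Step 1: removing separating equations.* A *round* replaces every $A\sim B$ by $A=pq$, $B=qp$ with new variables $p,q$, and then applies Lemma 3. The replacement preserves $\kappa$. Perform rounds until one of them does not decrease $\kappa$. The number of rounds and the sizes of all systems are polynomial.

The *side graph* of the result has the sides as vertices, an edge for each variable, and an *equation edge* joining the two sides of each equation. We claim that no equation edge is a bridge.

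Define a *height function* on a system to be an assignment of integers to the symbol boundaries such that:

- heights are constant along each side of a cyclic equation;
- heights are nondecreasing along the sides of a linear equation, and the two sides agree at both ends;
- the two occurrences of a variable have the same initial height and the same final height.

Suppose the equation edge of some $P\sim x'$ is a bridge. Give height $1$ to all sides connected to the $x'$-side without using this edge, and height $0$ to the others. Pull this height function back through the last round as follows.

- For R4, give the old $x$ the heights of the inserted word $sx$.
- For R3, let $x$ run from the height of the $P$-side to that of the $x'$-side.
- For R2, let the cancelled symbol have constant height.
- For R1, the erased variable was a bridge of the incidence graph. Add a constant to the heights on one component so that the heights at its two occurrences agree.

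We obtain a height function on the equations $A=pq$, $B=qp$ under which some variable strictly rises. But $p$ ends where $q$ begins, and $q$ ends where $p$ begins, so nothing rises. This proves the claim.

*Step 2: producing a crossing variable.* If no equation remains, we are done. Otherwise Kotzig's theorem gives a cycle in the side graph that alternates between variables and equation edges. So there are equations
$$u_iA_i\sim B_iu_{i+1}\qquad(i\in\mathbb Z/k)\tag{1}$$
with distinct variables $u_i$. Replace them by the single equation
$$z_1B_1z_2B_2\cdots z_kB_k\ \sim\ z_1A_2z_2A_3\cdots z_kA_1.\tag{2}$$
This preserves $\kappa$. We check that (1) and (2) are equisatisfiable for fixed values of the $A_i$ and $B_i$.

Given a solution of (1), put $W_i=u_iA_i$ and choose $z_i$ with $W_iz_i=z_iB_iu_{i+1}$. Then
$$W_i\,z_iA_{i+1}=z_iB_i\,W_{i+1},\tag{3}$$
and these identities combine to give (2).

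Conversely, let $U$ and $V$ be the values of the two sides of (2). Choose $W_1$ with $W_1V=UW_1$ and $2|U|\le|W_1|\le3|U|$. Comparing prefixes defines words $W_i$ that satisfy (3) and have length between $|U|$ and $4|U|$. By (3), $W_i$ ends with $A_i$. Writing $W_i=u_iA_i$ solves (1). So the replacement costs only a polynomial factor in $m$.

*Step 3: induction.* Apply Lemma 4 with $C$ the equation (2). Then $C'$ is a block with a crossing variable, so it is short. The system $R'$ has size $O(\kappa)$ and a smaller value of $\kappa$. We repeat the argument on $R'$. There are at most $\kappa$ repetitions, each costing a factor $2^{\mathrm{poly}(|E|)}$. ∎

## 3. Rearranging blocks

### Frames

In this section both sides of every block contain a variable, and the two sides may be exchanged.

A *corner* of a block is the place between two cyclically consecutive variable occurrences. It holds a constant word, possibly empty. Give each variable two vertices, its *start* and its *end*, and call these vertices *sectors*. Regard a corner between $x$ and $y$ as an edge from the end of $x$ to the start of $y$.

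The resulting graph, with the words on its edges but without the names of the variables, is the *frame* of the block. It is a disjoint union of cycles in which starts and ends alternate. Colour the corners of each cycle alternately with two colours. If a frame $F$ has $n$ starts, its *excess* $\mathrm{ex}(F)$ is $n$ minus the number of cycles.

A *link* consists of a start, an end, and a bijection between their two pairs of corners. Each variable defines a link, whose bijection tells which corner follows which. Thus a block on $F$ amounts to $n$ disjoint links that string the corners into exactly two cyclic words. Its *sign* is the parity of its bijection from starts to ends, relative to some fixed bijection.

To *contract* a link $\ell$, remove its sectors and concatenate the matched corners. The link is *proper* if no corners close up into a cyclic word. In that case we obtain a frame $F/\ell$. There are three kinds of proper links.

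| Kind | Description | Effect of contraction | Change in excess |
|---|---|---|---|
| joining | between two cycles | merges them | $0$ |
| twisted | within a cycle, changing colours | leaves one cycle | $-1$ |
| splitting | within a cycle, preserving colours | splits it | $-2$ |

A *sub-block* is obtained by keeping some variables and regarding the others as parts of the corner words. Its frame is the corresponding contraction.

### The exchange move

**Lemma 6.** *For arbitrary words $c_1,\dots,c_6$, the equations*
$$z\,c_1\,y\,c_2\,y\,c_3\ \sim\ z\,c_6\,r\,c_5\,r\,c_4\tag{4}$$
$$Z\,c_2\,Y\,c_1\,Y\,c_6\ \sim\ Z\,c_3\,R\,c_4\,R\,c_5\tag{5}$$
*are equisatisfiable. A solution of either gives a solution of the other whose row is longer by at most a constant factor.*

*Proof.* Given a solution of (4), choose $x$, no longer than the row, with
$$G:=z\,c_6\,r\,c_5\,r\,c_4\,x=x\,c_1\,y\,c_2\,y\,c_3\,z.$$
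Put $Z=rc_4xc_1y$, $Y=yc_3G$ and $R=Gc_6r$. Then
$$\begin{aligned}Zc_2Yc_1Yc_6&=rc_4\,(xc_1yc_2yc_3z)\,c_6rc_5\,(rc_4xc_1y)\,c_3Gc_6=(rc_4Rc_5)(Zc_3Gc_6),\\ Zc_3Rc_4Rc_5&=(Zc_3Gc_6)(rc_4Rc_5).\end{aligned}$$
The passage from (4) to (5) is an involution, so the converse follows. ∎

In a full block, any three variables of distinct types form a sub-block of the shape (4). We call it a *triple*. A *move* replaces a triple (4) by (5).

Both (4) and (5) have as frame the hexagon with consecutive corners $c_1,\dots,c_6$. Their bijections from starts to ends differ by a 3-cycle. So **a move preserves the frame, the sign, fullness and solvability, and it changes $m$ by at most a polynomial factor.** A move of a sub-block is also a move of the block. Blocks connected by moves are *equivalent*.

A cycle of length two in a frame is a *digon*. In a full block, a digon comes from two variables occurring as $wMx$ and $wM'x$. Merging $w$ and $x$ gives a full block $b_0$. We view the original block as $b_0$ with the digon *placed* on one of its variables, in one of two ways.

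**Lemma 7.**

1. *A hexagon carries exactly three full blocks, and any two of them differ by one move.*
2. *Any two distinct corners of a full block can be put on opposite sides by at most one move.*
3. *Any two placements of a digon on a full block $b_0$ are $O(1)$ moves apart.*

*Proof.* (1) A block (4) is determined by its division of the hexagon into two halves. The move, and the move with the sides exchanged, give the other two divisions.

(2) Suppose both corners lie on $A$. Both arcs between them contain variables, so we can choose a crossing variable in one arc and a repeated variable in the other. Complete these to a triple. The two given corners then lie in different corners of its hexagon, and one of the three divisions separates them.

(3) First let $b_0$ have three variables. The digon can be regarded as attached to either sector of its variable, and moves of $b_0$ do not disturb this attachment. So it can be carried along every link of each of the three blocks. These links join every start to every end. Those between adjacent sectors change colours, and those between opposite sectors preserve colours. Hence going along three sides of the hexagon and back along the diagonal interchanges $M$ and $M'$. In general, apply this to at most two triples. ∎

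### Classification

A block is *rich* if it has a full sub-block with four variables whose frame is a single octagon. A block is *symmetric* if, ignoring constants, it arises from
$$y\,X\,y\,Y\ \sim\ r\,\overleftarrow X\,r\,\overleftarrow Y\tag{6}$$
by subdividing variables. Here $X,Y$ are words of crossing variables, possibly empty, and the arrow denotes reversal. To *subdivide* $x$ is to replace both its occurrences by $x_1\cdots x_k$. Symmetric blocks are wild, and a wild sub-block of a symmetric block is symmetric.

**Lemma 8.** *A full block that is not symmetric is $O(1)$ moves from a rich block.*

*Proof.* By merging variables we may assume that there is no digon. Given a triple, any fourth variable occurs in two corners of its hexagon, possibly equal. If these corners have the same colour, the four variables have an octagon as frame and we are done. Otherwise the corners are adjacent or opposite.

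Suppose the adjacent case occurs. Then some full sub-block with four variables has a digon $wMx$, $wM'x$. Choose it with as few variable occurrences in $MM'$ as possible. The whole block has no digon, so we may assume that a variable $u$ occurs in $M$.

By minimality, $u$ does not occur in $M'$. If it occurs twice in $M$, we have an octagon. Otherwise its second occurrence lies in a corner of the hexagon. By Lemma 7(3), we can place the digon so that merging it puts $M$ into a corner of the same colour. This again gives an octagon.

It remains to treat the case that, for every triple, every other variable occurs in opposite corners. All these other variables are then crossing, so the block is $yXyY\sim rX'rY'$. The opposite pairs in (4) are $(c_1,c_4)$, $(c_2,c_5)$ and $(c_3,c_6)$. Taking each crossing variable in turn as $z$ shows that $X',Y'$ are the reversals of $X,Y$, in some order. So the block is symmetric. ∎

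**Proposition 9.** *Two rich blocks with $n$ variables, the same frame and the same sign are $O(n)$ moves apart.*

*Proof.* We first prove equivalence, by induction on $n$. The words in the corners play no role here. An automorphism of a frame means a graph automorphism that preserves starts and ends. It maps equivalence classes to equivalence classes. The frame $F$ of a rich block has excess at least $3$.

**The case $n=4$.** Here $F$ is an octagon. Every full block contains a twisted link $\ell$ whose contraction is full. By Lemma 7(1), each twisted link $\ell$ determines in this way one class $[\ell]$.

The sectors of $\ell$ are at distance $1$ or $3$. Call the middle corner of the shorter arc between them the *centre* of $\ell$. In the block $zppqq\sim zrr$, the links $p,q$ have distance $1$ and centres two steps apart. In $zpqqp\sim zrr$, they have distances $3$ and $1$ and the same centre. Automorphisms act transitively on corners, so $[\ell]$ depends only on the colour of the centre.

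A reflection exchanges the colours. It also changes the sign, since it acts as a transposition on one kind of sector and as a double transposition on the other. So there is exactly one class for each sign.

For a given sign, call a twisted link *usable* if its centre has the corresponding colour. Each start has usable links to one antipodal pair of ends, and consecutive starts use different pairs.

**Frames with a digon.** Merging a digon preserves richness. By Lemma 7(3), we can attach the digon to the same sector in the same way in both blocks. The two blocks then share a link whose contraction is rich in both, and induction applies. From now on $F$ has no digon.

**The case $n=5$.** Fix the sign. Call a link $\ell$ *good* if $F/\ell$ is an octagon. By the case $n=4$, a good link determines a class $[\ell]$, and every rich block lies in such a class. If a good link $\ell'$ is usable in $F/\ell$, then $[\ell]=[\ell']$. There are two frames to consider.

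*(a) A decagon.* The good links are the twisted ones, and all automorphisms preserve the sign. Number the corners by $\mathbb Z/10$, and let $\ell_c$ be the twisted link between the two sectors of corner $c$. Every good link $\ell$ is disjoint from two consecutive links $\ell_c,\ell_{c+1}$, and one of these is usable in $F/\ell$. So it suffices to connect the $\ell_c$.

In $F/\ell_c$, either $\ell_{c+3}$ or $\ell_{c+2}$ is usable. By symmetry, the same alternative holds for all $c$. In the first case all $[\ell_c]$ coincide. In the second, $[\ell_c]$ depends only on the parity of $c$. The link of distance $3$ with centre $c+2$ in $F/\ell_c$ is then also usable. In $F$ this link joins opposite sectors. The reflection through those sectors fixes it and exchanges the parities, so again all classes coincide.

*(b) A hexagon $P$ and a square $Q$.* The good links are the joining ones. Write $P\to Q$ for links with start in $P$ and end in $Q$. The six rotations of the frame preserve the sign. They act simply transitively on the links of a given direction and colour behaviour (preserving or changing).

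Let $\ell$ be a link $P\to Q$. A disjoint joining link is twisted in $F/\ell$ exactly when its colour behaviour is opposite to that of $\ell$. In cyclic order, the sectors of $F/\ell$ are
$$e_1,\ s_1,\ e_2,\ s_2,\ e_3\quad(\text{from }P),\qquad s_3,\ e_4,\ s_4\quad(\text{from }Q).$$
Up to reversing this order, the usable links join $s_1,s_3$ to $e_1,e_3$ and join $s_2,s_4$ to $e_2,e_4$.

The three links $s_3e_1$, $s_3e_3$, $s_4e_2$ all determine $[\ell]$. The rotations relating them generate all six rotations, so $[\ell]$ is invariant under rotations. The link $s_2e_4$ has direction $P\to Q$ and the other colour behaviour. Hence all links $P\to Q$ determine $[\ell]$. By the same argument with starts and ends exchanged, every link $Q\to P$ determines the same class as some link $P\to Q$.

**The case $n\ge6$.** Every frame of excess at least $3$ carries rich blocks of both signs. Indeed, contract joining links and then twisted links until an octagon remains.

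Fix the sign, and call $\ell$ *admissible* if it is proper and $\mathrm{ex}(F/\ell)\ge3$. By induction, an admissible link determines a class $[\ell]$. Call two disjoint links *compatible* if contracting both gives a frame of excess at least $3$. Compatible links determine the same class. It remains to connect all admissible links by compatibility.

- *One cycle.* An admissible splitting link is compatible with a link joining the two new cycles, and we can choose that link to be twisted in $F$. A twisted link is compatible with every disjoint link $\ell_c$, defined as in (a). This connects all admissible links.
- *Several cycles.* An admissible link within one cycle is compatible with a joining link, so we need only connect the joining links. With at least three cycles, disjoint links joining different pairs of cycles are compatible, and this connects them all. With two cycles, $\mathrm{ex}(F)\ge4$, so disjoint joining links of opposite colour behaviour are compatible. The disjointness graph on their pairs of sectors is connected and contains a triangle. So links of both colour behaviours are all connected.

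**Counting moves.** Let $b,b'$ be the given blocks, with $n>4$. Let $\ell$ be a variable of $b'$ outside one of its octagon sub-blocks. We show that $O(1)$ moves turn $b$ into a block that contains $\ell$ and has a rich contraction along $\ell$. Contracting $\ell$ in both blocks and repeating then proves the proposition.

Let $X_0$ consist of the variables of an octagon sub-block of $b$ and the variables of $b$ using the sectors of $\ell$. Thus $|X_0|\le 6$. Choose a minimal set $X\supseteq X_0$ such that $\ell$ is admissible for the frame $F_X$ of the sub-block on $X$. It suffices to bound $|X|$, since we can then apply the equivalence just proved to this sub-block.

The variables in $X\setminus X_0$ are links of $F'=F_X/\ell$. By minimality, none is joining. At most two are improper, because an improper one must close up a corner containing $\ell$. If none is proper, then $|X|\le8$.

Otherwise minimality gives $\mathrm{ex}(F')\le4$. The start of a digon of $F'$ belongs to a variable of $X_0$ or to an improper link, so there are at most $8$ digons. Hence $F'$ has at most $2\cdot4+8$ starts. ∎

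**Corollary 10.** *The full blocks on a frame with $n$ starts fall into $\mathrm{poly}(n)$ families, such that any two blocks in one family are $O(n)$ moves apart.*

*Proof.* By Lemma 8 and Proposition 9, two families cover the blocks that are not symmetric. For a symmetric block, Lemma 7(3) lets us put the digons in a prescribed arrangement with $O(n)$ moves. So it suffices to count blocks of the form (6) on a given frame.

In the frame of (6), identify the sectors of $y$ with those of $r$. For consecutive variables $a,a'$ of $yXyY$, the end of each is then adjacent to the start of the other. The resulting graph has at most two components, so the frame has at most four cycles. It therefore has $O(n^4)$ automorphisms. The block is determined by $|X|$ and an isomorphism of frames. ∎

## 4. Solutions as curves

A *track* $D$ is a finite directed graph together with a thickening to a ribbon surface $\Sigma(D)$, possibly non-orientable. Every vertex is a *merge* (two edges in, one out), a *split* (one in, two out), or has one edge in and one out. We write $|D|$ for the number of edges.

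As usual, $\Sigma(D)$ is foliated by *ties*, the segments across the ribbons. Its boundary has a *cusp* at each merge and each split. The cusps cut the boundary into *corners*, each running forward from a split to a merge. A boundary circle without cusps is a *closed corner*. Label each corner by the word of edges along which it runs, so that every edge occurs exactly twice as a letter. If no corner is closed, this defines a frame $F(D)$, with the merges as starts and the splits as ends.

A *curve* is a two-sided simple closed curve in $\Sigma(D)$ that crosses the ties in the forward direction. A *pass* is a crossing with the middle tie of an edge. A *multicurve* $\Lambda$ is a disjoint union of curves. Its *support* is the subtrack of the edges it uses.

Inside the surface of its support, $\Lambda$ cuts each tie into two outer pieces and some inner pieces. The outer pieces run along corners. The inner pieces line up into strips, called *gaps*. A gap either runs from a merge to a split or is closed; we cut a closed gap open at any point.

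Regard gaps as variables and edges as constants. Reading along the two sides of each component gives a system $b(\Lambda)$ of cyclic equations. It is solvable: assign to each gap the word of edges it follows. The positions of this solution are the passes. Two faces are paired when they face each other along a tie.

**Lemma 11.** *Suppose a wild block $b$ has a solution with no empty value and no closed orbit. Then there are a track $D$ with $|D|=O(|b|)$ and a curve $\gamma$ with support $D$ such that $b$ arises from $b(\gamma)$ by renaming or erasing constants. In particular, $m(b)\le m(b(\gamma))$.*

*Proof.* Besides the positions of the row, consider the cuts between consecutive positions. Pair the faces of cuts that correspond to each other strictly inside the two occurrences of a variable. A closed orbit of cuts would give a closed orbit of the following positions. So all orbits of cuts and of positions are paths, and there are $O(|b|)$ of them.

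Make each orbit a ribbon whose strands are its members, in path order. The cuts following an orbit of positions divide into consecutive orbits of cuts, with one division for each variable that ends there. Likewise, consecutive orbits of cuts combine into an orbit of positions where variables begin. Join the ribbons accordingly by splits and merges. The row becomes a curve $\gamma$ whose gaps are the variables of $b$. Send each ribbon of positions to its letter and every other edge to the empty word. ∎

**Lemma 12.** *Let $D$ be a track without closed corners. All solvable blocks on $F(D)$ have the same sign.*

*Proof.* Let $b$ be such a block, with $n$ variables. We first show that $b=b(\gamma)$ for a curve $\gamma$ with support $D$.

Write the sides of $b$ on the two boundary circles of an annulus, and glue the two occurrences of each variable. The resulting surface $S$ has boundary $F(D)$, and $\chi(S)=-n=\chi(D)$. Take a solution without closed orbits and draw its positions as segments across the annulus. The orbits become disjoint arcs, one for each edge of $D$. Each arc joins the two occurrences of its letter and is co-oriented by the reading direction.

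Cut $S$ along these arcs, and cut $\Sigma(D)$ along its middle ties. The two cut surfaces have the same boundary circles and the same Euler characteristic. The second is a union of discs, so the first is too. Hence there is a homeomorphism $S\to\Sigma(D)$ that respects corners and takes the arcs to the middle ties. It takes the core of the annulus to a curve $\gamma$, up to isotopy. The corners occur along the sides of $\gamma$ in the same order as in $b$, so $b(\gamma)=b$.

Now we compute the sign. Orient each vertex of $\Sigma(D)$ and number the strands of $\gamma$ through it from left to right. This gives $N$ *slots*, which $\gamma$ permutes in an $N$-cycle. An edge with $w$ passes maps an interval of $w$ slots at its tail to an interval at its head, preserving or reversing the order. Let $t$ be the number of reversing edges.

Modify the permutation on each reversing edge so that it sends the last slot to the last slot and reverses the other $w-1$. This multiplies its sign by $(-1)^{w-1}$. Since $\gamma$ is two-sided, the sum of $w$ over the reversing edges is even. So the new permutation has sign $(-1)^{N-1+t}$.

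Let each slot stand for the space immediately to its right. Except at the last slot of each tail interval, the new permutation follows the gaps, and no gap is closed. Its first-return map to those $|D|$ last slots is therefore a permutation of the edges with sign $(-1)^{|D|-1+t}$.

This permutation sends the rightmost incoming edge of each vertex to its rightmost outgoing edge. It sends the left incoming edge of each merge to the left outgoing edge of the split where that merge's gap ends. So the sign of the bijection from merges to splits depends only on $D$. ∎

### Loops

Let $P$ be a proper subarc of a curve $\gamma$, from a pass $p$ to a pass $q$ on the same tie. Suppose that a given side of $\gamma$ points the same way along the tie at $p$ and at $q$. Suppose also that no pass of $P$ lies between them. Closing $P$ by a jump from $q$ to $p$ gives a shorter curve $\delta$, which we call a *loop* of $\gamma$. We consider loops up to isotopy.

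Push $\delta$ slightly off $\gamma$. It then meets $\gamma$ and the centre lines of the gaps of $\gamma$ only along the jump, which runs almost parallel to a tie. This gives the following property.

**(∗)** *The curve $\gamma$ and the centre lines of its gaps cross $\delta$ only from one fixed side to the other, and $\gamma$ crosses $\delta$ at least once.*

In particular, $\delta$ does not separate the surface of the support of $\gamma$. Note also that a loop of $\delta$ whose arc avoids the jump is again a loop of $\gamma$.

**Lemma 13.** *Let $D$ be a track.*

1. *Given a curve $\gamma$ and a point on it between passes, there is a multicurve $\Lambda$, possibly empty, with $m(b(\gamma))\le 2^{\mathrm{poly}(|D|)}m(b(\Lambda))$. It has $O(|D|)$ components, and they are loops of $\gamma$ whose arcs avoid the point.*
2. *Let $\delta$ be a component of a multicurve $\Lambda$ with $O(|D|)$ components. Then*
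$$m(b(\Lambda))\le \mathrm{poly}(|D|)\;m(b')\;m(b(\Lambda\setminus\delta))$$
*for a solvable block $b'$ of size $O(|D|)$. Its variables are the gaps of $\Lambda$ with both sides on $\delta$, in their order along $\delta$. Up to constants, $b'$ is a sub-block of $b(\delta)$.*

*Proof.* (1) Cut $\gamma$ at the point, subdividing at most two variables, to obtain a linear equation. Run Lemma 3 on its given solution. We maintain the following description: the rows are one subarc of $\gamma$ and some loops, all disjoint, and faces are paired exactly when they face each other along a tie.

R1 changes no row. R2 and R4 delete an initial part of the arc, after which the neighbours of each deleted pass face each other.

For R3, let the equation be $xU=PxQ$, and let $k$ be the length of the value of $P$. The variable $x$ pairs positions $0$ and $k$ through opposite sides. So the subarc between these positions defines a loop. Draw this loop alongside the first $k$ positions, on the side that reads $P$, and delete the first $|x|$ positions of the arc. The deletion makes room for the jump. The new rows are described by $P\sim x'$ and $U=x'Q$.

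At the end only loops remain. The final system arises from $b(\Lambda)$ by subdividing variables, which does not increase $m$.

(2) Apply Lemma 4 with $R$ the equation of $\delta$, and put $b'=R'$. By the description of its orbits, $C'$ arises from $b(\Lambda\setminus\delta)$ by subdivision. Another component can enter a gap of $\delta$ only at its beginning and can leave only at its end. So every variable of $b'$ is a whole gap of $\delta$. ∎

We call $\delta$ *wild in $\Lambda$* or *tame in $\Lambda$* according as this block $b'$ is wild or tame.

## 5. Symmetric blocks

**Lemma 14.** *Suppose $b(\gamma)$ is symmetric and $\Lambda$ is a multicurve of loops of $\gamma$. Then at most one component is wild in $\Lambda$.*

*Proof.* Collapse each boundary circle of the surface of the support of $\gamma$ to a point. The result is a closed surface $S$. It is an annulus around $\gamma$ whose boundary circles are glued according to (6). The glued edges are made of centre lines of gaps. Let $S^\circ$ be $S$ punctured at the endpoints of the unsubdivided edges of (6). Then $\chi(S^\circ)<0$.

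The half-turn $(\vartheta,t)\mapsto(-\vartheta,-t)$ of the annulus respects the gluing. It induces an involution $\iota$ of $S$ with finitely many fixed points. The quotient is a disc with boundary word $yXyY$, in which each crossing edge is folded in half and the two copies of $y$ are glued. So $S/\iota$ is the projective plane.

We claim that $\iota$ preserves the isotopy class in $S^\circ$ of every co-oriented simple closed curve that the edges cross only positively. Indeed, no arc of such a curve in the annulus returns to the side it came from, so its arcs are parallel. The curve meets $y$ and $r$ equally often, because it meets the two sides equally often. We can therefore place its crossing points symmetrically, and the half-turn preserves the family of parallel arcs. By (∗), the claim applies to all loops of $\gamma$.

Suppose $\delta_1,\delta_2$ are both wild in $\Lambda$. For each $i$, choose an inner piece of a tie with both ends on the first side of $\delta_i$, and another with both ends on its second side. Join these two pieces by two parallel arcs across a thin annulus around $\delta_i$. This gives a simple closed curve $\theta_i$, co-oriented by the forward direction. The sets $\delta_1\cup\theta_1$ and $\delta_2\cup\theta_2$ are disjoint.

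With $\delta_i$ in the position (∗), the edges of $S$ cross the tie pieces positively, and they cross the thin annulus in one direction only. Let the two joining arcs spiral sufficiently often in the appropriate direction. Then the edges cross these arcs positively too. So $\iota$ also preserves the isotopy class of $\theta_i$.

The curve $\delta_i$ crosses the co-oriented curve $\theta_i$ algebraically twice. On the other hand, $\theta_i$ crosses the co-oriented curve $\delta_i$ algebraically zero times. Both curves are nonseparating.

Choose an $\iota$-invariant complete hyperbolic metric on $S^\circ$ and replace the four curves by geodesics. Each geodesic is $\iota$-invariant. Disjoint curves have disjoint or equal geodesics. Equality between the two pairs is impossible, since each curve crosses its own partner essentially. So the two unions $\delta_i\cup\theta_i$ have disjoint $\iota$-invariant neighbourhoods.

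Neither neighbourhood is orientable, since otherwise the two algebraic crossing numbers would agree up to sign. Their images are disjoint non-orientable open subsets of the projective plane. This is impossible, since the projective plane does not contain two disjoint Möbius bands. ∎

**Proposition 15.** *Solvable symmetric blocks are short.*

*Proof.* Take a solution without closed orbits and erase the empty variables. If the block becomes tame, use Lemma 2. Otherwise it is still symmetric, and by Lemma 11 it suffices to bound $m(b(\gamma))$.

Put $\delta_0=\gamma$. Given $\delta_j$, apply Lemma 13(1), cutting at the jump if $j>0$. The resulting curves are loops of $\gamma$. As long as some component is tame in the current multicurve, remove it by Lemma 13(2) and Lemma 2. By Lemma 14, at most one component survives. If there is one, call it $\delta_{j+1}$.

The curves get shorter, so the sequence is finite. Put $a_j=\log_2 m(b(\delta_j))$. For some $K=\mathrm{poly}(|D|)$, we have $a_j\le a_{j+1}+K$, and the last $a_j$ is at most $K$.

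The supports decrease, so there are at most $|D|$ different supports. A curve whose block has no crossing variable separates the surface of its own support. Hence, if $\delta_{j+1}$ has the same support as $\delta_j$, then (∗) shows that its wild block is full.

By Corollary 10, the indices therefore fall into $\mathrm{poly}(|D|)$ groups, within each of which the $a_j$ differ by at most $\mathrm{poly}(|D|)$. Start at $j=0$. Repeatedly jump to the last index in the current group and then advance by one. No group is visited twice, so $a_0\le\mathrm{poly}(|D|)$. ∎

## 6. Extending a solution to a larger track

An *ear* of a track is a new directed path attached at both ends. It leaves from a point $s$ on a corner and arrives at a point $t$ on a corner. Write $t\rightsquigarrow s$ if walking forward along a corner from $t$ reaches $s$. The ear is *backward* if $t\rightsquigarrow s$.

**Lemma 16.** *Let $\delta$ be a loop of $\gamma$. The support of $\gamma$ arises from that of $\delta$ by successively adding ears that are not backward. If $b(\delta)$ has no crossing variable, the first ear can be chosen to join its two sides.*

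*Proof.* Consider tracks $T$ drawn in the surface of the support of $\gamma$, transversely to the ties. Their supports are defined as for curves. We prove the following claim by induction on the number of passes of $\eta$.

*Claim. If an ear $\eta$ of $T$, also drawn transversely to the ties, is not backward, then the support of $T\cup\eta$ arises from the support of $T$ by adding ears that are not backward.*

Let $\eta$ run from $s$ to $t$. If it has no pass, there is nothing to prove.

*Case 1: $\eta$ uses an edge of the support of $T$.* On that edge, some pass of $\eta$ is adjacent to a strand of $T$. Pinch them together. This replaces $\eta$ by shorter ears $\eta_1$ from $s$ to $p$ and $\eta_2$ from $q$ to $t$, where $q$ lies just after $p$ on a corner.

If both were backward, then $p\rightsquigarrow s$ and $t\rightsquigarrow q$, and so $t\rightsquigarrow s$. Thus one of them is not backward, and we add it first. Suppose it is $\eta_1$. In $T\cup\eta_1$, a walk along a corner from $t$ to $q$ would have to arrive along $\eta_1$, and so would first reach $s$. Hence $\eta_2$ is not backward in $T\cup\eta_1$. The case in which $\eta_2$ is added first is symmetric. Apply induction twice.

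*Case 2: otherwise, $\eta$ uses some edge twice.* Pinch two adjacent passes together. This gives a shorter ear $\eta'$ from $s$ to $t$, which omits the part between the two passes. That part becomes a second shorter ear $\eta''$, which leaves $\eta'$ on one side and returns on the other.

The two sides of $\eta'$ lie on different corners of $T\cup\eta'$, since otherwise $t\rightsquigarrow s$. So $\eta''$ is not backward. Apply induction twice.

*Case 3: neither.* Then $\eta$ is itself an ear of the support of $T$. Along any corner of that support, the outermost strands of $T$ form part of a corner of $T$. So $\eta$ is not backward for the support either. This proves the claim.

By (∗), the crossings with $\delta$ cut $\gamma$ into ears that all leave one side of $\delta$ and arrive on the other. Add them to $T=\delta$ one at a time. None is backward, since a corner starting on the arrival side never leaves that side. The first assertion follows from the claim.

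For the second, start the induction with one of these ears. In Case 1, one of $\eta_1,\eta_2$ again joins the two sides of $\delta$, and we add that one first. In Case 2, $\eta'$ does so. If $b(\delta)$ has no crossing variable, an ear joining its two sides must leave the support of $\delta$. So this process ends in Case 3. ∎

**Lemma 17.** *Let $D'$ arise from $D$ by adding an ear that is not backward, and let $b$ be a solvable block on $F(D)$. Assume one of the following:*

- *$b$ is rich;*
- *$b$ is wild, is not symmetric and has no crossing variable, and the ear joins its two sides.*

*Then $F(D')$ carries a solvable rich block $b'$ with $m(b')\le\mathrm{poly}(|D'|)\,m(b)$.*

*Proof.* Let the ear have label $h$. It leaves a corner $c=c'c''$ and arrives at a corner $d=d'd''$. There are two ways in which its ribbon can be attached.

| Type | Corners replacing $c,d$ | New start | New end |
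|---|---|---|---|
| I | $c'h,\ hd'',\ c'',\ d'$ | $\{c'h,\ d'\}$ | $\{hd'',\ c''\}$ |
| II | $c'hd'',\ h,\ c'',\ d'$ | $\{h,\ d'\}$ | $\{h,\ c''\}$ |

If $c=d$, then $c=c'gd''$ for some word $g$, because the ear is not backward. In this case the entries $c''$ and $d'$ of the table stand for the single corner $g$.

Let $c^\flat$ be the other corner at the sector where $c$ begins. Let $d^\sharp$ be the other corner at the sector where $d$ ends. In any block on $F(D)$, write $v$ for the variable before $c$ and $c^\flat$, and $u$ for the variable after $d$ and $d^\sharp$.

First let $b$ be rich. In each case below, we use Lemma 7(2) to put two specified corners on opposite sides. We rotate these sides to words $A,B$ and choose $x$ with $Ax=xB$ and $|x|\le|A|$. For every word $H$ we then have
$$HAx\sim xBH.\tag{7}$$

*Case 1: type I and $c\ne d$.* Take $A=d''A_0d'$, $B=c''B_0c'$ and $H=h$. Then (7) reads
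$$hd''A_0\,d'\,x\ \sim\ x\,c''B_0\,c'h.$$

*Case 2: type II and $c\ne d^\sharp$.* Take $A=A_0d^\sharp u$, $B=c''B_0c'$ and $H=hd''u$. Put $x'=ux$ and $u'=d''u$. After rotation, (7) reads
$$h\,u'A_0\,d^\sharp\,x'\ \sim\ x'\,c''B_0\,c'hd''.$$
The remaining occurrence of $u$ is preceded by $d''$, and we read that factor as $u'$ too.

*Case 3: type II and $d\ne c^\flat$.* This is Case 2 with all words reversed.

*Case 4: type I, $c=d$ and $c^\flat\ne d^\sharp$.* Take $A=A_0d^\sharp u$, $B=vc^\flat B_0$ and $H=vc'hd''u$. Put $x'=uxv$, $u'=d''u$ and $v'=vc'$. After rotation, (7) reads
$$x'\,c'h\,u'A_0\,d^\sharp\ \sim\ x'\,c^\flat B_0\,v'\,hd''.$$
The factor $vcu$, which lies in $A_0$ or $B_0$, is read as $v'gu'$.

*Remaining case.* If none of these applies, then $c$ lies on a digon. Regard $u$ as part of the corner words. This merges the digon and leaves a rich sub-block, for which the ear is still not backward. Repeat until one of the cases applies, and afterwards regard the absorbed variables as variables again. Each part of an old corner word occurs exactly once in the new block, so they still occur twice.

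In every case, comparison with the table shows that the new block has frame $F(D')$. Its values have length at most $\mathrm{poly}(|D'|)\,m(b)$. Deleting $x$ or $x'$ leaves the arrangement of variables in $A\sim B$. So the new block is at most one move from a rich block.

Under the second assumption, $c$ and $d$ are already on opposite sides. Since $u$ is not crossing, so are $c$ and $d^\sharp$. Hence Case 1 or Case 2 applies without a move. The new block is full. It is not symmetric, because it has a wild sub-block that is not symmetric. Lemma 8 finishes the proof. ∎

## 7. Proof of the main results

**Proposition 18.** *Solvable blocks with a crossing variable are short.*

*Proof.* Let $z$ be a crossing variable, and take a solution without closed orbits. We may assume that the row is nonempty.

If $z$ is empty, write the block as $zA'\sim zB'$. In the given alignment the values are $A'=pq$ and $B'=qp$, and we can take $p$ nonempty. Set $z=p$. Align the row $ppq$ so that the two occurrences of $z$ are the two copies of $p$. This only replaces each position of $p$ by two paired positions, so it creates no closed orbit.

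Thus we may assume that $z$ is nonempty. Erase all empty variables. If the block is now tame or symmetric, use Lemma 2 or Proposition 15. Otherwise Lemma 11 gives a curve $\gamma$ with support $D$ such that $b(\gamma)$ is full and not symmetric. It suffices to bound $m(b(\gamma))$.

Choose a maximal sequence $\gamma=\gamma_0,\gamma_1,\dots,\gamma_s$ in which each curve is a loop of the preceding one and each $b(\gamma_i)$ is wild and not symmetric. The sequence is finite because loops are shorter.

By maximality, the block of every loop of $\gamma_s$ is tame or symmetric. The same then holds for all its sub-blocks. Apply Lemma 13(1) to $\gamma_s$, and remove the components one at a time by Lemma 13(2). Lemma 2 and Proposition 15 give
$$m(b(\gamma_s))\le2^{\mathrm{poly}(|D|)}.$$
If $s=0$, we are done.

Otherwise apply Lemma 16 to each pair of consecutive curves. It shows that $D$ arises from the support of $\gamma_s$ by adding ears that are not backward. There are at most $|D|$ ears, however large $s$ is. If $b(\gamma_s)$ is full, make it rich by Lemma 8. If it is not full, choose the first ear to join its two sides.

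Applying Lemma 17 to the ears in turn gives a solvable rich block $b^*$ on $F(D)$ with $m(b^*)\le2^{\mathrm{poly}(|D|)}$. By Lemma 12, $b^*$ and $b(\gamma)$ have the same sign. By Lemma 8 and Proposition 9, they are $O(|D|)$ moves apart. Hence $m(b(\gamma))\le2^{\mathrm{poly}(|D|)}$. ∎

**Proof of Theorem 1.** Propositions 5 and 18 give the length bound. To decide satisfiability in NP, guess the lengths of the values in binary. Solvability with prescribed lengths can be tested in polynomial time [11, 12]. NP-hardness, already for a single quadratic equation, is proved in [12]. ∎

**Proof of the Corollary.** A word equation $U=V$ is the group equation $UV^{-1}=1$ with positive unknowns, which gives hardness.

For membership, consider a positive solution of an equation $W=1$ of length $n$. A free reduction matches the letters of the value of $W$ without crossings. It therefore divides the symbol occurrences into $O(n)$ pairs of mutually inverse pieces. Each pair has one piece in a positive occurrence and one in a negative occurrence.

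Guess this cancellation pattern and introduce a variable for each pair. Equate the two factorizations of every repeated unknown, and equate the factorization of every constant with its letter. The result is a quadratic system of word equations of length $O(n)$. The given solution satisfies it, and each of its solutions gives a positive solution of $W=1$. Now apply Theorem 1. ∎
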